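\documentclass{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\bA}{\mathbb A}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Admissibility of root valuation strata]{Admissibility of root valuation strata and the homotopy type of affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
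\maketitle

\section{Introduction}
Root valuation strata were introduced by Goresky, Kottwitz and MacPherson \cite{GKM} in order to organize affine Springer fibers into families. Let $G$ be a semisimple complex group with maximal torus $T$, root system $R$ and Weyl group $W$. Put $\cO=\mathbb C[[\epsilon]]$ and $F=\mathbb C((\epsilon))$. An integral regular semisimple element $u\in\mathfrak g(F)$ has an affine Springer fiber
\[
X^u=\{g\in G(F)/G(\cO):\Ad(g)^{-1}u\in\mathfrak g(\cO)\}.
\]
Conjugate $u$ over $\bar F$ to an element $u'\in\ft(\bar F)$. The Galois action on $u'$ is described by some $w\in W$, and $r(\alpha)=\val\alpha(u')$ defines a function $r$ on $R$. The $W$-orbit $s$ of $(w,r)$ depends only on the image of $u$ in $\bA(\cO)$, where $\bA=\ft/W$. The points with a given $s$ form the stratum $\bA(\cO)_s$.

The main theorem of \cite{GKM}, Theorem 8.2.2 there, applies to any connected reductive group over an algebraically closed field in which $|W|$ is invertible. Put $\delta_r=\sum_{\alpha\in R}r(\alpha)$ and $c_w=\dim\ft-\dim\ft^w$. The theorem says that a non-empty stratum is $N$-admissible (membership is decided modulo $\epsilon^N$) whenever
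\[
N>\delta_r+c_w.
\]
It also says that the stratum is locally closed, irreducible and non-singular, and gives its codimension.

This bound already loses something for $SL_3$. Identify $\bA$ with the space of cubics $y^3+ay+b$, take $w=1$, and let $r$ be constant with integer value $\nu$. The stratum is given by $\val a\ge2\nu$, $\val b\ge3\nu$ and $\val(4a^3+27b^2)=6\nu$. Membership is decided modulo $\epsilon^{3\nu+1}$, whereas the theorem asks for $N>6\nu$.

Our first aim is to find the exact bound, for the same groups and fields as in \cite{GKM}. For $0\le t\le r(\alpha)$ let $h(\alpha,t)$ be the Coxeter number of the irreducible component of $\{\beta\in R:r(\beta)\ge t\}$ that contains $\alpha$, and put
\[
\kappa(r)=\max_{\alpha\in R}\int_0^{r(\alpha)}h(\alpha,t)\,dt.
\]
Theorem \ref{thm.adm} says that \emph{a non-empty stratum is $N$-admissible if and only if $N>\kappa(r)$}. One always has $\kappa(r)\le\delta_r$. When $R$ is irreducible and $r$ is constant, $\kappa(r)$ is $\delta_r$ divided by the rank. For $E_8$ and $r=1$, for instance, $240$ is replaced by $30$. For $GL_n$ the number $\kappa(r)$ is classical: it appears in the work of Kuo and Lu \cite{KuL} on sufficiency of jets, and in Brink's form of the continuity of roots \cite{Br}.

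Our second aim is to prove the property for which the strata were designed. It is expected in \cite{GKM} that the cohomology of $X^u$ is locally constant along each stratum. Theorem \ref{thm.hom} says more: \emph{the homotopy type of $X^u$ depends only on $s$}, and a path in the stratum, lifted to $\ft$, determines a homotopy equivalence between the fibers at its ends. This holds for every $G$ and every parahoric level. In particular the fundamental group and the integral cohomology ring are constant along strata.

Several earlier papers address the cohomological question. For constant $r$ it is settled by the pavings of \cite{GKM2}. Chen \cite{Ch} treats the cohomology for $GL_n$, using compactified Jacobians. Bouthier \cite{Bo} studies the $\ell$-adic homology of affine Springer fibers for reductive groups, using singular support on infinite-dimensional stacks. We use neither \cite{Ch} nor \cite{Bo}, and we claim no priority for $\ell$-adic statements. What is new in Theorem \ref{thm.hom} is the passage to homotopy types.

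The induction that proves Theorem \ref{thm.hom} has a history. It combines DeBacker's descent and recovery \cite{DB}, which builds on work of Waldspurger, with the reduction to twisted Levi subgroups of Kim and Murnaghan \cite{KM}. Tsai \cite{Ts} used this combination to stratify a single affine Springer fiber. We run it in families and with sheaves of spaces, which remember how the pieces are glued. The additional ingredient is Lemma \ref{lem.jordan}. It is a graded, non-abelian version of the fact that character sheaves have nilpotent singular support \cite{Mi}.

We also answer a question left open in \cite{GKM}: the closure of a stratum need not be a union of strata (Proposition \ref{prop.clos}).

Some things are not done here. Theorem \ref{thm.hom} is proved only over $\mathbb C$, and it produces no homeomorphisms. We say nothing about characteristics dividing $|W|$, nor about the question in \cite{GKM} of whether $r$ determines $w$.

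\section{Basic notation and definition of $\kappa(r)$}
\subsection{Notation concerning $G$}
Until further notice $G$ is connected reductive over an algebraically closed field $k$ in which $|W|$ is invertible. We write $f=(f_1,\dots,f_n):\ft\to\bA$ for the quotient map, given by basic invariants of degrees $d_1\le\dots\le d_n$. We regard $\Delta=\prod_{\alpha\in R}\alpha$ as a function on $\bA$. Put $\cO=k[[\epsilon]]$ and $F=k((\epsilon))$, with $\val\epsilon=1$. As in \cite[4.1]{GKM}, fix a topological generator $\tau$ of the tame Galois group of $F$. References to \cite{GKM} follow the numbering of the arXiv version.

\subsection{Review of the strata}\label{sub.strata}
The set $\ft_w(\cO)_r$ consists of the integral points $u$ of $\ft$ over the maximal tame extension of $F$ such that $w\tau(u)=u$ and $\val\alpha(u)=r(\alpha)$ for all $\alpha\in R$. Its image under $f$ is $\bA(\cO)_s$. We will use two facts. Every $u\in\ft(\bar F)$ with $f(u)\in\bA(\cO)$ and $\Delta(u)\ne0$ lies in some $\ft_w(\cO)_r$ \cite[proof of Lemma 7.3.1]{GKM}. A non-empty $\ft_w(\cO)_r$ is the complement of finitely many hyperplanes in a $k$-vector space \cite[\S6]{GKM}.

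Let $d(w,r)$ be the codimension of $\ft_w(\cO)_r$ in the twisted form $\ft_w(\cO)$. The codimension of $\bA(\cO)_s$ found in \cite{GKM} is $d(w,r)+(\delta_r+c_w)/2$.

\subsection{Levi subgroups}\label{sub.levi}
We recall some consequences of the hypothesis on $|W|$; see \cite[\S\S11.1, 14]{GKM}. For $x\in\ft$, the roots vanishing at $x$ form the root system $R_M$ of a Levi subgroup $M$, and the stabilizer of $x$ is its Weyl group $W_M$. Every $R_M$ arises in this way. Simple roots are linearly independent in $\ft^*$, and there are decompositions
\[
\ft=\ft^{W_M}\oplus\bigoplus_C\ft_C,\qquad \bA_M:=\ft/W_M=\ft^{W_M}\times\prod_C\bA_C.
\]
Here $C$ runs through the irreducible components of $R_M$, and $\ft_C$ is spanned by the coroots of $C$. Write $f_M:\ft\to\bA_M$ for the quotient map. The morphism $\bA_M\to\bA$ is \'etale at $f_M(x)$.

The Coxeter number $h_C$ is the largest degree of a basic invariant of $C$, and this degree occurs once. The number of roots in $C$ is $h_C$ times the rank.

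\subsection{Properties of $\kappa(r)$}
Define $\kappa(r)$ as in the introduction, with $\kappa(r)=0$ if $R$ is empty. Since $h(\alpha,t)$ is at most the number of roots $\beta$ with $r(\beta)\ge t$, we have $\kappa(r)\le\delta_r$.

Clearly $\kappa(r)$ is the largest of the numbers $\kappa(r|_C)$, where $C$ runs through the components of $R$. Suppose that $R$ is irreducible with Coxeter number $h$. Put $\nu=\min r$, $r_0=r-\nu$ and $R_M=\{\alpha:r_0(\alpha)>0\}$. Then
\begin{equation}\label{eq.rec}
\kappa(r)=h\nu+\kappa(r_0|_{R_M}).
\end{equation}

\section{Structure of the strata}
\subsection{The exact bound for admissibility}
\begin{theorem}\label{thm.adm}
Let $s$ be the orbit of $(w,r)$, assume that $\bA(\cO)_s$ is non-empty, and let $N$ be a positive integer.
\begin{enumerate}
\item If $N>\kappa(r)$, then $\bA(\cO)_s$ is $N$-admissible. Its image in $\bA(\cO/\epsilon^N\cO)$ is locally closed, irreducible and non-singular, of codimension $d(w,r)+(\delta_r+c_w)/2$.
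\item If $N\le\kappa(r)$, then every point of $\bA(\cO)_s$ is congruent modulo $\epsilon^N$ to a point $b\in\bA(\cO)$ with $\val\Delta(b)\ne\delta_r$. In particular $\bA(\cO)_s$ is not $N$-admissible.
\end{enumerate}
\end{theorem}
The proof is given in section \ref{sec.adm}.

\subsection{Affine Springer fibers along a stratum}
In this subsection $k=\mathbb C$ and $G$ is semisimple. For a parahoric subgroup $\mathbf P\subset G(F)$ put
\[
X^u_{\mathbf P}=\{g\in G(F)/\mathbf P:\Ad(g)^{-1}u\in\Lie\mathbf P\},
\]
with its classical topology. Choose $\gamma\in G(\bar F)$ such that $\gamma^{-1}\tau(\gamma)$ normalizes $T$ and represents $w$. Then $\Ad(\gamma)$ embeds $\ft_w(\cO)_r$ in $\mathfrak g(F)$. Square brackets denote homotopy classes of maps.

\begin{theorem}\label{thm.hom}
\hfill
\begin{enumerate}
\item Let $J$ be a closed cube of any dimension, and let $v:J\to\ft_w(\cO)_r$ be a map whose power series coefficients are continuous. Put $u=\Ad(\gamma)v$ and
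\[
\cX=\{(j,g)\in J\times G(F)/\mathbf P: g\in X^{u(j)}_{\mathbf P}\}.
\]
For every $j\in J$ and every CW complex $A$, the restriction map $[\cX,A]\to[X_{\mathbf P}^{u(j)},A]$ is bijective.
\item If two integral regular semisimple elements $u,u'\in\mathfrak g(F)$ have the same invariant $s$, then $X^u_{\mathbf P}$ and $X^{u'}_{\mathbf P}$ are homotopy equivalent.
\end{enumerate}
\end{theorem}
The proof is given in section \ref{sec.hom}.

\subsection{Closures of strata}
\begin{proposition}\label{prop.clos}
For $G=SL_4$ there are strata $S,S'$ such that the closure of $S$ meets $S'$ but does not contain it.
\end{proposition}
\begin{proof}
Identify $\bA$ with the space of quartics $y^4+ay^2+by+c$. Let $S$ be the stratum with $w=1$ for which $r$ equals $2$ on two orthogonal pairs $\pm\alpha,\pm\beta$ and vanishes elsewhere. Its codimension is $4+4=8$. Modulo $\epsilon^4$ each of its points has the form $(y^2-z^2)^2$. So $S$ lies in the set defined by
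\[
b\equiv0,\qquad 4c\equiv a^2\pmod{\epsilon^4}.
\]
This set is closed and irreducible of codimension $8$, so it is the closure of $S$. It contains $(y^2-\epsilon^2)(y^2-4\epsilon^2)$ but not $y^4-\epsilon^3y$. Both quartics lie in the stratum $S'$ with $w=1$ and $r=1$.
\end{proof}

\section{The primitive vector field}
In this section $R$ is irreducible with Coxeter number $h$, and $\ft=\ft_R$. Let $\mathbf e=(0,\dots,0,1)\in\bA$. We view $D=\partial/\partial f_n$ as a $W$-invariant rational vector field on $\ft$, homogeneous of degree $-h$. This is Saito's primitive vector field \cite{Sa}. Over $\mathbb C$ the transversality proved below is closely related to results in \cite[\S5]{Be}. We give a proof that is valid over $k$.

\subsection{An identity for Coxeter numbers}
Fix $\alpha\in R$. For a Levi subsystem $E$ of rank two put $h_E=|E|/2$. Then
\begin{equation}\label{eq.cox}
\sum_{E\ni\alpha}(h_E-2)=h-2.
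\end{equation}
This is equivalent to a formula of Orlik, Solomon and Terao \cite{OST}, and is quickly checked. The quadratic form $\sum_{\beta\in R}(\beta,\cdot)^2/(\beta,\beta)$ is $W$-invariant and has trace $|R|=nh$. Hence $\sum_{\beta\in R}\cos^2(\alpha,\beta)=h$. The same sum over $E$ equals $h_E$. The roots $\pm\alpha$ contribute $2$, and every other root lies in exactly one $E$ containing $\alpha$.

\subsection{Transversality to the discriminant}
\begin{lemma}\label{lem.trans}
Let $x\in\ft$, let $R_M$ be the set of roots vanishing at $x$, and let $C$ be a component of $R_M$. Let $g_C$ be a basic invariant of $C$ of degree $h_C$. Then $Dg_C$ is regular and non-zero at $x$.
\end{lemma}
\begin{proof}
The case $n=1$ is trivial, so assume $n\ge2$. Choose basic invariants $g_i$ for $W_M$, adapted to the decomposition in \ref{sub.levi} and including $g_C$. Since $\bA_M\to\bA$ is \'etale at $f_M(x)$, each $Dg_i$ is regular at $x$.

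Fix $\alpha\in C$ and put $\mathfrak a=\ker\alpha$. The maps from $\ft/\langle s_\alpha\rangle$ to $\bA_M$ and $\bA$ are \'etale at the generic point of $\mathfrak a$. So we may define rational functions on $\mathfrak a$ by
\[
\omega=D(\alpha^2)|_{\mathfrak a},\qquad \omega_i=\frac{\partial(\alpha^2)}{\partial g_i}\Big|_{\mathfrak a}.
\]
We have $\omega=\sum_i(Dg_i)\,\omega_i$. The function $\omega_i$ vanishes unless $g_i$ belongs to $C$. If it does belong to $C$, then $\omega_i$ comes from a function on $\mathfrak a\cap\ft_C$ that is homogeneous of degree $2-\deg g_i$. Write $\ord_x$ for the order of vanishing at $x$ on $\mathfrak a$. We conclude that
\begin{equation}\label{eq.ord}
\ord_x\omega\ge2-h_C,\quad\text{with strict inequality if }(Dg_C)(x)=0.
\end{equation}

The other root hyperplanes cut $\mathfrak a$ in hyperplanes $\ell_E=0$, one for each rank two Levi subsystem $E\ni\alpha$. The function $\omega$ is regular away from these. By \eqref{eq.ord}, applied to a general point of $\ell_E=0$, its pole along that hyperplane has order at most $h_E-2$. Since $\omega$ is homogeneous of degree $2-h$, equation \eqref{eq.cox} gives
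\[
\omega=c\prod_{E\ni\alpha}\ell_E^{\,2-h_E}\qquad\text{for some }c\in k.
\]
Suppose that $c\ne0$. The $E$ with $\ell_E(x)=0$ are those contained in $R_M$, and among these $h_E=2$ unless $E\subset C$. So \eqref{eq.cox} for $C$ gives $\ord_x\omega=2-h_C$, and the lemma follows from \eqref{eq.ord}.

It remains to exclude $c=0$. In that case $D\alpha=D(\alpha^2)/2\alpha$ has no pole along $\mathfrak a$. Thus $D$ has no pole along $\mathfrak a$ or any of its conjugates. Let $R'$ be the root system formed by the roots not conjugate to $\alpha$, and let $g$ be a basic invariant for the action of $W(R')$ on $\ft$. Then $Dg$ has no pole along the hyperplane of a root of $R'$ either, because $g$ is invariant under the corresponding reflection. So $Dg$ is a polynomial of degree $\deg g-h$.

Now $R'$ is empty, or is $A_1^n$ or $D_n$ in $B_n$ or $C_n$, or $D_4$ in $F_4$, or $A_2$ in $G_2$. In every case $\deg g<h$, so $Dg=0$. As $f_n$ is a polynomial in the invariants $g$, this contradicts $Df_n=1$.
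\end{proof}

\begin{corollary}\label{cor.monic}
For every $a\in\bA$ the polynomial $\Delta(a+y\mathbf e)$ has degree $n$ in $y$.
\end{corollary}
\begin{proof}
Since $\Delta$ is homogeneous of weight $nh$, it suffices to show that $\Delta(\mathbf e)\ne0$. Choose $x$ with $f(x)=\mathbf e$. Then $f(\lambda x)=\lambda^h\mathbf e$, so the tangent vector of this curve at $\lambda=1$ is $hD$. If the roots vanishing at $x$ had a component $C$, then $g_C$ would vanish along the curve $\lambda x$. Since $h$ is invertible in $k$, this would give $(Dg_C)(x)=0$, contrary to the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm.adm}}\label{sec.adm}
\subsection{The distance to the discriminant}
Let $\Omega$ be the completion of $\bar F$, with valuation ring $\cO_\Omega$. For $a,b\in\bA(\cO_\Omega)$ let $\val(b-a)$ be the least valuation of a coordinate of $b-a$. It measures congruence, and so does not depend on the coordinates. Let $u\in\ft(\cO_\Omega)$ be regular, and put $r(\alpha)=\val\alpha(u)$ and $a=f(u)$.

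When $R$ is irreducible and $\ft=\ft_R$ we will rescale as in \cite[11.1]{GKM}. Take $\nu,r_0,R_M$ as in \eqref{eq.rec}, choose $\varpi\in\Omega$ of valuation $\nu$, and put $u_0=\varpi^{-1}u$. Then $u_0$ is integral, and the roots vanishing on its reduction $x\in\ft$ are those in $R_M$.

\begin{proposition}\label{prop.upper}
If $b\in\bA(\cO_\Omega)$ and $\val(b-a)>\kappa(r)$, then $b=f(u')$ for some $u'\in\ft(\cO_\Omega)$ with $\val\alpha(u'-u)>r(\alpha)$ for all $\alpha\in R$.
\end{proposition}
\begin{proof}
We use induction on $|R|$, the case of empty $R$ being trivial. By \ref{sub.levi} we may assume that $R$ is irreducible and $\ft=\ft_R$. Let $b_0$ have coordinates $\varpi^{-d_i}b_i$. By \eqref{eq.rec},
\[
\val(b_0-f(u_0))\ge\val(b-a)-h\nu>\kappa(r_0|_{R_M})\ge0.
\]
By Hensel's lemma $b_0$ lifts to a point $b_M\in\bA_M(\cO_\Omega)$ with $\val(b_M-f_M(u_0))=\val(b_0-f(u_0))$. By induction $b_M=f_M(u_0')$, where $\val\alpha(u_0'-u_0)>r_0(\alpha)$ for $\alpha\in R_M$. The reduction of $u_0'$ is $W_M$-conjugate to $x$, hence equal to $x$. So the same inequality holds for $\alpha\notin R_M$, where $r_0(\alpha)=0$. Take $u'=\varpi u_0'$.
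\end{proof}

\begin{proposition}\label{prop.lower}
Suppose that $R$ is irreducible and $\ft=\ft_R$. Let $\phi=(\phi_1,\dots,\phi_n)$ be a tuple in $\cO_\Omega[[y]]$ with $\phi(0)=a$. Assume that either \textup{(a)} $\phi(y)=a+y\mathbf e$, or \textup{(b)} $\nu>0$ and $\phi_n'(0)$ is a unit. Then $\Delta(\phi(y))=0$ for some $y\in\Omega$ of valuation $\kappa(r)$.
\end{proposition}
\begin{proof}
Again we use induction on $|R|$. Put $\psi_i(y)=\varpi^{-d_i}\phi_i(\varpi^hy)$. Recall that $d_i<h$ for $i<n$. In both cases, therefore, the coefficients of $\psi$ are integral and tend to $0$, and the reduction of $\psi$ is $f(x)+cy\mathbf e$ with $c\in k^\times$. By \eqref{eq.rec} and homogeneity it suffices to find a zero of $\Delta(\psi(y))$ of valuation $\kappa(r_0|_{R_M})$.

Suppose that $R_M$ is empty. By Corollary \ref{cor.monic} the reduction of $\Delta(\psi(y))$ is a non-constant polynomial, and its constant term is not $0$. By Weierstrass preparation $\Delta(\psi(y))$ has a zero that is a unit.

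Otherwise choose a component $C$ of $R_M$ for which $\kappa(r_0|_C)$ is largest. Lift $\psi$ to a point of $\bA_M(\cO_\Omega[[y]])$ whose value at $y=0$ is $f_M(u_0)$, and project it to $\bA_C$. By Lemma \ref{lem.trans} the result satisfies (b) for $C$. By induction the discriminant of $C$ vanishes on it at some $y$ of valuation $\kappa(r_0|_C)$. This discriminant divides $\Delta$ on $\bA_M$, so $\Delta(\psi(y))=0$.
\end{proof}

\subsection{Proof of part (1)}
Let $u\in\ft_w(\cO)_r$, and let $b\in\bA(\cO)$ be congruent to $f(u)$ modulo $\epsilon^N$. Take $u'$ as in Proposition \ref{prop.upper}. It is algebraic over $F$ and has root valuations $r$. By \ref{sub.strata} it lies in $\ft_{w'}(\cO)_r$ for some $w'$. We must show that $w'=w$.

Write $y\sim y'$ when $\val(y/y'-1)>0$. We know that $\alpha(u')\sim\alpha(u)$ for all $\alpha$. Applying $\tau$ gives
\[
(w'\alpha)(u')\sim(w\alpha)(u)\sim(w\alpha)(u').
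\]
Thus $z=w'w^{-1}$ satisfies $(z\beta)(u')\sim\beta(u')$ for all $\beta\in R$. Suppose that $z$ has order $q>1$. The pointwise stabilizer in $W$ of the fixed space of $z$ in $X_*(T)\otimes\mathbb R$ is generated by reflections. So some root $\beta$ vanishes on that space, and then $\sum_{i=0}^{q-1}z^i\beta=0$. Evaluating at $u'$ and dividing by $\beta(u')$, we find that $q=0$ in $k$, which is impossible.

This proves $N$-admissibility. The other assertions follow from \cite[Theorem 8.2.2]{GKM}, since by \cite[\S5]{GKM} they may be tested at any level at which the stratum is admissible.

\subsection{Proof of part (2)}
Let $a\in\bA(\cO)_s$. Choose a component $C$ of $R$ with $\kappa(r|_C)=\kappa(r)$, and let $\mathbf e$ be the last coordinate vector of the factor $\bA_C$. By Proposition \ref{prop.lower}(a), the non-zero polynomial $p(y)=\Delta(a+\epsilon^Ny\mathbf e)\in\cO[y]$ has a root in $\cO_\Omega$. Divide $p$ by the largest possible power of $\epsilon$ and reduce modulo $\epsilon$. We get a non-zero polynomial over $k$ that has a root $c\in k$. If $c'\in k$ is not a root, then $\val p(c)>\val p(c')$. One of these two valuations differs from $\delta_r$. The proof of Theorem \ref{thm.adm} is complete.

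\section{Families of twisted affine Springer fibers}
From now on $k=\mathbb C$. We put $F_m=\mathbb C((\epsilon^{1/m}))$, with valuation ring $\cO_m$, and take $\tau(\epsilon^t)=e^{2\pi it}\epsilon^t$. To prove Theorem \ref{thm.hom} by induction we must allow twisted groups, more lattices and non-constant coefficients. ``Sheaf'' always means sheaf of spaces. The facts (S1)--(S6) that we need about sheaves are collected in the appendix.

\subsection{Twisted loop groups}
Let $H$ be a connected reductive complex group and $\theta$ an automorphism of $H$ of finite order. Let $\fh$ be the Lie algebra of the \emph{derived} group of $H$. With $\sigma=\theta\tau$, put
\[
\cL=H(\bar F)^\sigma,\qquad \fl=\fh(\bar F)^\sigma,\qquad Q=H^\theta.
\]
The elements of $\fl$ are the Laurent series $\sum_t y_t\epsilon^t$ with $y_t$ in
\[
V(t)=\{y\in\fh:\theta y=e^{-2\pi it}y\}.
\]
Let $\fl_t$ (respectively $\fl_{t+}$) consist of the series of valuation $\ge t$ (respectively $>t$). We will use two results of Vinberg \cite{Vi,Vi2}. The group $Q$ has finitely many nilpotent orbits in $V(t)$. Every nilpotent element of $V(t)$ is part of an $\mathfrak{sl}_2$-triple whose semisimple member is fixed by $\theta$.

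Let $m$ be a sufficiently divisible integer, and let $H(\cO_m)_+$ be the kernel of $H(\cO_m)\to H$. Put $K=\cL\cap H(\cO_m)$ and $K_+=\cL\cap H(\cO_m)_+$, so that $K/K_+=Q$. The partial affine flag variety $Y=\cL/K$ (see \cite{PR}) lies in $\Gr_H=H(F_m)/H(\cO_m)$. All such spaces carry the inductive limit of the classical topologies.

\begin{lemma}\label{lem.fix}
The set $Y$ is open and closed in $\Gr_H^\sigma$, and $\cL/K_+\to Y$ is a principal $Q$-bundle.
\end{lemma}
\begin{proof}
Lift a point of $\Gr_H^\sigma$ to the principal $H$-bundle $H(F_m)/H(\cO_m)_+$. The action of $\sigma$ on the lift defines a class in $H^1(\mathbb Z/m,H)$. Each class is open in the space of cocycles, because $H^1(\mathbb Z/m,\Lie H)=0$ for any action. So the class is locally constant on $\Gr_H^\sigma$, and where it is trivial the fixed lifts form a principal $Q$-bundle. Finally $H^1(\mathbb Z/m,H(\cO_m)_+)$ is trivial, since the group is pro-unipotent. Hence the fixed lifts are exactly the points of $\cL/K_+$.
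\end{proof}

\subsection{Definition of families}\label{sub.fam}
Fix a closed cube $J$. A \emph{family} is a map $u:J\to\fl$ of the form $u(j)=\Ad(\gamma)v(j)$, with the following properties. The element $\gamma\in H(F_m)$ is independent of $j$. For some maximal torus $T\subset H$ we have $v(j)=\sum_t v_t(j)\epsilon^t\in(\fh\cap\Lie T)(F_m)$, with each $v_t$ continuous. For each root $\alpha$ the number $r(\alpha)=\val\alpha(v(j))$ is finite and independent of $j$.

The \emph{depth} of $u$ is $\nu=\min r$, or $\infty$ if there are no roots. Note that $v_t=0$ for $t<\nu$. For $t\in\mathbb Q$ put
\[
\cX_t=\{(j,gK)\in J\times Y:\Ad(g)^{-1}u(j)\in\fl_t\},
\]
and let $\cX_{t,j}$ be the fiber over $j$.

These spaces are of the kind allowed in the appendix, by an argument from \cite{KL}. Given $(j,gK)\in\cX_t$, write $\gamma^{-1}g\in\mu(\epsilon^{1/m})\,n\,H(\cO_m)$. Here $\mu\in X_*(T)$, and $n$ lies in the unipotent radical of a fixed Borel subgroup containing $T$. The coordinates of $n$ are polynomials in $\Ad(n)^{-1}v(j)$ and the $\alpha(v(j))^{-1}$. So $n$ is bounded in terms of $r$ and $t$. Hence $\cX_t$ is closed in $J\times\bigcup_\mu\gamma\mu(\epsilon^{1/m})Y_0$, for a fixed projective variety $Y_0\subset\Gr_H$. This union is locally finite. Thus $\cX_t$ is locally compact and finite-dimensional, and each fiber is triangulable.

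\subsection{Steady sheaves}
Let $\tilde\cX_t$ be the preimage of $\cX_t$ in $J\times\cL/K_+$. The coefficient of $\epsilon^t$ in $\Ad(g)^{-1}u(j)$ defines a continuous $Q$-equivariant map
\[
\varphi:\tilde\cX_t\to V(t).
\]
So a $Q$-equivariant sheaf $\cF$ on $V(t)$ gives a sheaf $\cF_\cX$ on $\cX_t$. We call $\cF$ \emph{steady} if
\[
\Gamma(\cX_t,\cF_\cX)\to\Gamma(\cX_{t,j},\cF_\cX)
\]
is an equivalence for every $j\in J$. Pullbacks and global sections preserve finite limits. Hence a finite limit of steady sheaves is steady.

\begin{theorem}\label{thm.steady}
If $u$ is a family of depth $\nu$ and $t<\nu$, then every $Q$-equivariant sheaf on $V(t)$ is steady.
\end{theorem}
This is proved in section \ref{sec.hom}.

\subsection{Changing the base point}\label{sub.base}
Let $S$ be a maximal torus of $Q$. For $x\in X_*(S)\otimes\mathbb Q$, conjugation by $\epsilon^x$ carries $\cL$ to the twisted loop group of $\theta_x=\mathrm{Int}(e^{-2\pi ix})\circ\theta$. It carries $u$ to a family of the same depth. The torus $S$ is still maximal in $H^{\theta_x}$.

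Transporting the objects attached to $\theta_x$ back to $\cL$, we get groups $K_x\supset K_{x+}$ and Moy--Prasad lattices $\fl_{x,t}\supset\fl_{x,t+}$. We also get a space $\cX_{x,t}$, and a notion of steadiness \emph{at $(x,t)$} for $K_x/K_{x+}$-equivariant sheaves on $\fl_{x,t}/\fl_{x,t+}$.

To make these explicit, embed $H$ in a general linear group so that $S$ is diagonal, with weights $\chi_a$. Then $g\in\cL$ lies in $K_x$ if and only if
\begin{equation}\label{eq.K}
\val g_{ab}+\langle\chi_a-\chi_b,x\rangle\ge0\qquad\text{for all }a,b.
\end{equation}
For $K_{x+}$, replace $g$ by $g-1$ and make the inequality strict. A term $y\epsilon^{t'}$ of $S$-weight $\chi$ lies in $\fl_{x,t}$ if and only if $t'+\langle\chi,x\rangle\ge t$. Strict inequality describes $\fl_{x,t+}$.

Now fix $t$, and put $V=V(t)$. Let $\lambda\in X_*(S)$ and $c\in\mathbb Z$. Write $V_c$, $V_{\ge c}$, $V_{>c}$ for the corresponding sums of weight spaces of $\lambda$. Let $P_\lambda=Q_\lambda U_\lambda$ be the subgroup of $Q$ on which $\lim_{z\to0}\lambda(z)q\lambda(z)^{-1}$ exists, $Q_\lambda$ being the centralizer of $\lambda$. There is a proper $Q$-equivariant map
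\[
\pi:B=Q\times^{P_\lambda}V_{\ge c}\to V.
\]
A $Q_\lambda$-equivariant sheaf $\cF$ on $V_c$ pulls back to $V_{\ge c}$. It therefore induces a $Q$-equivariant sheaf $\tilde\cF$ on $B$.

\begin{lemma}\label{lem.near}
Let $\eta>0$ be rational and sufficiently small. The group and the vector space attached to $(\eta\lambda,t+\eta c)$ are $Q_\lambda$ and $V_c$. A sheaf $\cF$ is steady at $(\eta\lambda,t+\eta c)$ if and only if $\pi_*\tilde\cF$ is steady at $(0,t)$.
\end{lemma}
\begin{proof}
By \eqref{eq.K} and the lines after it, the two groups attached to $\eta\lambda$ are the preimages in $K$ of $P_\lambda$ and $U_\lambda$. The two lattices are the preimages in $\fl_t$ of $V_{\ge c}$ and $V_{>c}$. This gives the first assertion. It also shows that
\[
\cX_{\eta\lambda,t+\eta c}=\varphi^{-1}(V_{\ge c})/P_\lambda=(\tilde\cX_t\times_VB)/Q.
\]
By proper base change (S1), the direct image of $\cF_\cX$ on $\cX_t$ is $(\pi_*\tilde\cF)_\cX$. The same holds over each $j\in J$.
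\end{proof}

\section{Proofs of Theorems \ref{thm.steady} and \ref{thm.hom}}\label{sec.hom}
We prove Theorem \ref{thm.steady} by induction on $\dim\fh$. If $\fh=0$, then $Y$ is discrete and $\cF_\cX$ is constant on each component of $J\times Y$, so there is nothing to prove. Assume that $\fh\ne0$. We first treat certain sheaves at the level $t=\nu$, and then reduce all lower levels to this one.

\subsection{Constancy along Jordan classes}
In this subsection and the next, $V=V(\nu)$. For a $\theta$-stable Levi subgroup $M\subset H$ write $\fm=\fh\cap\Lie M=\mathfrak z\oplus\fm'$, where $\mathfrak z$ is the center and $\fm'$ the derived algebra. Put $Z=V\cap\mathfrak z$. Let $Z^\circ$ be the set of elements of $Z$ whose centralizer in $\fh$ is $\fm$.

We call a $Q$-equivariant sheaf on $V$ \emph{Jordan constant} if it is locally constant on $Z^\circ+n_0$, for every such $M$ and every nilpotent $n_0\in V\cap\fm'$.

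\begin{lemma}\label{lem.jordan}
In the situation of \textup{\ref{sub.base}}, suppose that $t=\nu$ and $c<0$. Then $\pi_*\tilde\cF$ is Jordan constant for every $\cF$.
\end{lemma}
\begin{proof}
Every element of $V_c$ is nilpotent. By Lemma \ref{lem.near} and Vinberg's theorem for $\theta_{\eta\lambda}$, the group $Q_\lambda$ has finitely many orbits on $V_c$. The orbits form a Whitney stratification. They induce a $Q$-stable algebraic Whitney stratification of $B$, and $\tilde\cF$ is locally constant on its strata.

Let $b\in B$ and $y=\pi(b)$. Let $I\subset V$ be the image under $d\pi$ of the tangent space at $b$ to the stratum through $b$. Identify $V^*$ with $V(-\nu)$ by the Killing form. We claim that
\begin{equation}\label{eq.nil}
\text{every $\xi\in I^\perp$ is nilpotent and commutes with $y$.}
\end{equation}
By equivariance we may assume that $b=[1,y]$. Then $I$ contains $[\fh^\theta,y]$ and $V_{>c}$. Orthogonality to the first space means that $[y,\xi]=0$. Orthogonality to the second means that all $\lambda$-weights of $\xi$ are at least $-c$. They are thus positive, and $\xi$ is nilpotent.

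Fix $M$ and $n_0$. Let $\mathcal U\subset V\cap\fm$ be the open set on which $\ad y$ is invertible on $\fh/\fm$. It contains $Z^\circ+n_0$. If $y\in\mathcal U$, then \eqref{eq.nil} shows that $I^\perp$ consists of nilpotent elements of $\fm$, so that $I^\perp\subset\fm'$. Therefore
\begin{equation}\label{eq.big}
I+(V\cap\fm)=V\qquad\text{and}\qquad I\supset Z.
\end{equation}
The first relation says that $\pi$ is transverse to $\mathcal U$ on each stratum. So $B'=\pi^{-1}(\mathcal U)$ inherits a Whitney stratification.

For $b\in B'$ write $\pi(b)=z(b)+n(b)$, with $z(b)\in Z$ and $n(b)\in\fm'$. Put $\rho(b)=|n(b)-n_0|^2$, using a Hermitian norm. By the second relation in \eqref{eq.big}, the map $z$ is a submersion on each stratum of $B'$. For the same reason $(z,\rho)$ is a submersion on a stratum wherever $\rho$ is one.

Let $O$ be an open ball with compact closure in $Z^\circ$. Being semialgebraic, $\rho$ has finitely many critical values on each stratum. Choose $\delta>0$ so that none lies in $(0,2\delta)$, and so that $O+n\subset\mathcal U$ whenever $n\in V\cap\fm'$ and $|n-n_0|^2<2\delta$. Then $(z,\rho)$ is proper over $O\times[0,2\delta)$. By (S6) the sheaf $\cG=(z,\rho)_*(\tilde\cF|_{B'})$ is locally constant on $O\times(0,2\delta)$.

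Consider the tube defined by $z\in O$ and $\rho\le\delta$. Stratify it by separating $\rho<\delta$ from $\rho=\delta$. On it $z$ is a proper stratified submersion to $O$. By (S6) the direct image $\mathcal H$ of $\tilde\cF$ under this map is locally constant. Restriction to $\rho=0$ gives a map
\[
\mathcal H\to\cG|_{O\times\{0\}}=(\pi_*\tilde\cF)|_{O+n_0}.
\]
By (S1), on stalks this is $\Gamma(\{z\}\times[0,\delta],\cG)\to\cG_{(z,0)}$. That map is an equivalence, because $\cG$ is locally constant on $\{z\}\times(0,\delta]$. Hence $\pi_*\tilde\cF$ is locally constant on $O+n_0$.
\end{proof}

\subsection{Descent to a Levi subgroup}
\begin{lemma}\label{lem.descent}
Assume Theorem \ref{thm.steady} for all smaller values of $\dim\fh$. Then every Jordan constant sheaf $\cF$ on $V$ is steady at $(0,\nu)$.
\end{lemma}
\begin{proof}
Let $M\supset T$ be the Levi subgroup whose roots are those with $r(\alpha)>\nu$. It is the centralizer of $v_\nu(j)$ for every $j$, and it is a proper subgroup. The group $\gamma M\gamma^{-1}$ over $\bar F$ is $\sigma$-stable. Indeed, its Lie algebra is spanned by the eigenvectors of $\ad u(j)$ whose eigenvalues have valuation $>\nu$.

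We first show that $\cX_\nu\subset J\times(Y\cap\gamma\Gr_M)$. Choose a parabolic subgroup $MU$, and let $\mathfrak u=\Lie U$. Given $(j,gK)\in\cX_\nu$, write $\gamma^{-1}g\in g_Mn\,H(\cO_m)$ with $g_M\in M(F_m)$ and $n\in U(F_m)$. Put $y=\epsilon^{-\nu}\Ad(g_M)^{-1}v(j)\in\fm(F_m)$. The element $\Ad(n)^{-1}y$ is integral and lies in $y+\mathfrak u(F_m)$. Hence $y$ is integral. The determinant of $\ad y$ on $\mathfrak u$ is a unit, so the orbit map $U\to y+\mathfrak u$ is an isomorphism over $\cO_m$. Therefore $n\in U(\cO_m)$, as required.

Next we decompose $Y\cap\gamma\Gr_M$. Let $gK$ be a point of it, with $g\in\cL$. Then $g^{-1}\gamma\in H(\cO_m)M(F_m)$, so we can write
\[
g^{-1}\gamma=g_+\gamma'q,\qquad g_+\in H(\cO_m)_+,\quad q\in H,\quad \gamma'\in M'(F_m),
\]
where $M'=qMq^{-1}$. The group $g_+M'g_+^{-1}$ is $\sigma$-stable. Reducing modulo the maximal ideal, we see that $M'$ is $\theta$-stable. So the cocycle $g_+^{-1}\sigma(g_+)$ normalizes $M'$, and hence lies in $M'(\cO_m)_+$. It is a coboundary there. After adjusting $g_+$ and $\gamma'$ we thus have $g_+\in K_+$. Replacing $g$ by $gg_+$, we may take $g_+=1$.

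Now $g^{-1}$ carries $Y\cap\gamma\Gr_M$ to $Y\cap\Gr_{M'}$. It carries the orbit of $gK$ under $\cL\cap\gamma M(F_m)\gamma^{-1}$ to the flag variety $Y_{M'}$ of $(M',\theta)$. By Lemma \ref{lem.fix} for $M'$, this orbit is open and closed in $Y\cap\gamma\Gr_M$.

These orbits divide $\cX_\nu$ into disjoint open pieces, and it suffices to treat each piece. Replace $u,v,T$ by $\Ad(g)^{-1}u$, $\Ad(q)v$, $qTq^{-1}$. Then $M$ is $\theta$-stable, $\gamma\in M(F_m)$, and the piece is $\cX_\nu\cap(J\times Y_M)$.

Decompose $u=u_{\mathfrak z}+u'$ according to $\fm=\mathfrak z\oplus\fm'$. Then $u'$ is a family for $(M,\theta)$ of depth $>\nu$. The central part $u_{\mathfrak z}(j)$ has leading term $v_\nu(j)\epsilon^\nu$, and $v_\nu(j)\in Z^\circ$. So our piece is the space $\cX'_\nu$ attached to $u'$. Over it the principal $Q$-bundle reduces to the principal $M^\theta$-bundle $\tilde\cX'_\nu$, on which
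\[
\varphi(j,g)=v_\nu(j)+\varphi'(j,g).
\]
Since $u'$ has depth $>\nu$, the map $\varphi'$ takes values in the nilpotent cone $\mathcal N'$ of $V\cap\fm'$.

Pull $\cF$ back to $J\times\mathcal N'$ by $(j,n)\mapsto v_\nu(j)+n$. The result is $M^\theta$-equivariant. By hypothesis it is locally constant on each $J\times\{n\}$. By (S5) it is the pullback of an equivariant sheaf on $\mathcal N'$. Let $\cF'$ be the direct image of the latter on $V\cap\fm'$. On our piece $\cF_\cX$ coincides with $\cF'_{\cX'}$, and $\cF'$ is steady by induction.
\end{proof}

\subsection{Raising the level}
Call $(x,t)$ \emph{good} if every equivariant sheaf is steady at $(x,t)$.

\begin{lemma}\label{lem.raise}
Suppose that $t<\nu$ and that $(x,t)$ is not good. Then there is a point $(x',t')$ with $t<t'<\nu$ that is not good.
\end{lemma}
\begin{proof}
By \ref{sub.base} we may take $x=0$. Assume that all $(x',t')$ with $t<t'<\nu$ are good. Since $t<\nu$, the map $\varphi$ takes values in the nilpotent cone of $V=V(t)$. So it suffices to prove that direct images of sheaves on closed unions of nilpotent orbits are steady.

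We use induction on the number of orbits. By (S3), such a sheaf is a fiber product of sheaves coming from fewer orbits and a sheaf $\iota_*\cG$. Here $\iota$ is the inclusion of one orbit $Qe$, and $\cG$ is an equivariant sheaf on it. So we need only treat $\iota_*\cG$.

Let $\lambda$ be the cocharacter of $Q$ given by an $\mathfrak{sl}_2$-triple containing $e$, with $\lambda$ trivial if $e=0$. After conjugating $e$ we may assume that $\lambda\in X_*(S)$. Take $c=2$ in \ref{sub.base}.

By $\mathfrak{sl}_2$-theory the stabilizer $Q_e$ lies in $P_\lambda$, and $[\Lie U_\lambda,e]=V_{>2}$. Orbits of unipotent groups are closed, so $U_\lambda e=e+V_{>2}$. Consequently $\pi$ maps
\[
Q\times^{P_\lambda}(Q_\lambda e+V_{>2})
\]
isomorphically onto $Qe$. Moreover $Q_e$ is an extension of $(Q_\lambda)_e$ by a unipotent group, so these two groups are homotopy equivalent. By (S4), the sheaf $\cG$ is induced from a $Q_\lambda$-equivariant sheaf on $Q_\lambda e$. Let $\cF$ be the direct image of the latter on $V_2$. Again by (S4), $\iota_*\cG=\pi_*\tilde\cF$. This is steady by Lemma \ref{lem.near}, since $(\eta\lambda,t+2\eta)$ is good.
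\end{proof}

\subsection{End of the proof of Theorem \ref{thm.steady}}
Fix $m$ such that $\theta^m=1$ and $m\nu\in\mathbb Z$. Let $\Xi$ be a finite subset of $X^*(S)$ that spans it and contains all $\chi_a-\chi_b$, including $0$. Divide $(X_*(S)\otimes\mathbb R)\times\mathbb R$ into facets by the hyperplanes
\[
\langle\chi,x\rangle\in\tfrac1m\mathbb Z,\qquad \langle\chi,x\rangle-t\in\tfrac1m\mathbb Z\qquad(\chi\in\Xi).
\]
The facets are bounded, and $t=\nu$ is one of the hyperplanes. By Cramer's rule the vertices are rational points with bounded denominators. By \ref{sub.base} the groups and lattices attached to a rational point $(x,t)$ depend only on its facet. So does goodness.

Suppose that $t<\nu$ and that $(x,t)$ is not good. Among the vertices of its facet choose $(x',t')$ with $t'$ largest. Then $t\le t'\le\nu$. The facet contains the points $(x'+\eta\lambda,t'+\eta c)$ for small $\eta>0$, where $(\lambda,c)$ is an integral positive multiple of $(x-x',t-t')$.

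If $t'=\nu$, then $c<0$. Lemmas \ref{lem.near}, \ref{lem.jordan} and \ref{lem.descent}, applied to $\theta_{x'}$, would then show that $(x,t)$ is good. So $t'<\nu$, and by Lemma \ref{lem.near} the vertex $(x',t')$ is not good.

Alternating this step with Lemma \ref{lem.raise}, we obtain a sequence of vertices whose last coordinates increase strictly and remain below $\nu$. This is impossible, since their denominators are bounded. Theorem \ref{thm.steady} is proved.

\subsection{Proof of Theorem \ref{thm.hom}}
Take $H=G$ and $\theta=1$. The map $u$ of part (1) is a family of depth $\nu\ge0$. Up to conjugacy, $\mathbf P$ is the preimage in $K_x$ of the identity component of $K_x/K_{x+}$, for some rational $x$. For small $t<0$ we have $\Lie\mathbf P=\fl_{x,t}=\fl_{x,t+}$.

The space $\cX$ is then the finite covering of $\cX_{x,t}$ associated with the component group of $K_x/K_{x+}$. Let $\cF$ be the direct image of the constant sheaf $A$ under the map from this component group to a point. By Theorem \ref{thm.steady}, $\cF$ is steady. Thus $\Gamma(\cX,A)\to\Gamma(X_{\mathbf P}^{u(j)},A)$ is an equivalence, and (1) follows from (S2).

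Every torus over $F$ has trivial $H^1$. So any element with invariant $s$ is $G(F)$-conjugate to $\Ad(\gamma)v$ for some $v\in\ft_w(\cO)_r$. By \ref{sub.strata}, two such elements $v$ are joined by a path in $\ft_w(\cO)_r$. By (1), the fibers at the two ends corepresent the same functor $A\mapsto[\cX,A]$ on the homotopy category of CW complexes. Both fibers are triangulable by \ref{sub.fam}, so they are homotopy equivalent. This proves (2).

\section{Appendix. Sheaves of spaces}
All topological spaces here are second countable, locally compact, Hausdorff and of finite covering dimension. Sheaves take values in the $\infty$-category of spaces, and $\Gamma$ and direct images are understood in that sense. On such topological spaces equivalences of sheaves can be tested on stalks \cite[7.2.1.12, 7.2.3.6]{HTT}.

\subsection{Standard facts}
\begin{enumerate}
\item[(S1)] Direct image under a proper map commutes with arbitrary base change \cite[7.3.1.18]{HTT}.
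\item[(S2)] For the constant sheaf whose value is a CW complex $A$, we have $\pi_0\Gamma(X,A)=[X,A]$ \cite[7.1.0.1]{HTT}.
\item[(S3)] For an open inclusion $j$ with closed complement $i$, a sheaf $\cF$ is the fiber product of $j_*j^*\cF$ and $i_*i^*\cF$ over $i_*i^*j_*j^*\cF$ \cite[A.8]{HA}.
\item[(S4)] Pullback along $\mathbb R^d\times X\to X$ preserves sections over open subsets of $X$ \cite[A.2]{HA}. Hence pullback along the projection from a product with a manifold commutes with direct images. For a Lie group $Q$, equivariant sheaves are defined by descent along the spaces $Q^d\times X$. It follows that direct images under equivariant maps are equivariant. For a closed subgroup $Q'$, the $Q$-equivariant sheaves on $Q/Q'$ are the local systems on the classifying space of $Q'$.
\end{enumerate}

\subsection{Two consequences}
\begin{enumerate}
\item[(S5)] Let $p:J\times X\to X$ be the projection, $J$ being a closed cube. If $\cG$ is locally constant on each fiber of $p$, then $p^*p_*\cG\to\cG$ is an equivalence. The same holds for equivariant sheaves.
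\item[(S6)] Let $q$ be a proper smooth map from a Whitney stratified set to a manifold, submersive on each stratum. If $\cG$ is locally constant on the strata, then $q_*\cG$ is locally constant.
\end{enumerate}
To prove (S5), check it on stalks using (S1). It becomes the statement that a locally constant sheaf on $J$ has its stalk as space of sections. For (S6), Thom's first isotopy lemma \cite[Part I, 1.5]{GM} trivializes $q$ over small cubes, compatibly with the strata. By (S5) the sheaf $\cG$ is then pulled back from one fiber, and the assertion follows from (S1).

\end{document}
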